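\documentclass[12pt,a4paper,oneside,reqno]{amsart}

\usepackage{amssymb,cite,url,hyperref}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mx}{\mathrm{max}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[]{On the asymptotics of the principal Robin eigenvalue\\ and the smoothness of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\RR^n$ be a bounded set of finite perimeter, and let $E^\pm(\beta)$ be the principal eigenvalues of the Laplacians inside and outside $\Omega$ with the attractive Robin boundary condition of strength $\beta$. We show that for $n\le5$ the remainders $E^\pm(\beta)+\beta^2$, $\beta\to+\infty$, determine the smoothness of the boundary. They are $o(\beta^2)$ iff $\Omega$ is a vanishing chord-arc set, $O(\beta^{2/(1+\theta)})$ with $0<\theta<1$ iff the boundary is $C^{1,\theta}$, and $O(\beta)$ iff the boundary is $C^1$ with bounded mean curvature. For $n\ge6$ the last two estimates give smoothness outside a set of dimension at most $n-6$, and this bound is optimal. We also prove that $(-E^+(\beta)-\beta^2)/\beta$ converges for every Lipschitz domain, the limit being the maximal mean curvature in the viscosity sense, finite or infinite.
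\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^n$, $n\ge2$, be an open set with a non-empty compact Lipschitz boundary $\Sigma$, outward unit normal $\nu$ and surface measure $\sigma$. For $\beta>0$, the Laplacian with the Robin boundary condition $\partial f/\partial\nu=\beta f$ is generated in $L^2(\Omega)$ by the quadratic form
\[
h_\beta(f)=\int_\Omega|\nabla f|^2\dd x-\beta\int f^2\dd\sigma .
\]
We write $E_j(\Omega,\beta)$ for its min-max values. The principal eigenvalue is
\begin{equation}\label{eq-def}
E(\Omega,\beta):=E_1(\Omega,\beta)=\inf\frac{h_\beta(f)}{\|f\|^2_{L^2(\Omega)}},
\end{equation}
where it suffices to use real Lipschitz functions $f$ with compact support in $\RR^n$. For a half-space this infimum equals $-\beta^2$.

The limit $\beta\to+\infty$ occurs in reaction-diffusion problems \cite{LOS}, in surface superconductivity \cite{GS} and in the study of optimal trace inequalities \cite{KP}. Recently, the bound $E\ge-\beta^2-o(\beta^2)$ has served as the hypothesis for the infinite mass limit of Dirac operators on Lipschitz domains, where the size of the remainder controls the rate of convergence \cite{BKMP}.

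For $C^1$ boundaries one has $E_j(\Omega,\beta)=-\beta^2+o(\beta^2)$, see \cite{LOS,LZ,DK}. The second term was found by Pankrashkin \cite{P}: for piecewise smooth planar domains without convex corners,
\begin{equation}\label{eq-two}
E(\Omega,\beta)=-\beta^2-H_\mx\,\beta+o(\beta),
\end{equation}
where $H_\mx$ is the maximal curvature. The formula was extended to higher eigenvalues \cite{EMP}, to higher dimensions \cite{PP} and to $C^{1,1}$ boundaries \cite{KP}. There $H_\mx$ is the maximal mean curvature; for us the mean curvature is the sum of the principal curvatures. Further terms were computed in \cite{HK,PP2}. Convex corners change the leading coefficient \cite{LP,BP,KOP}, and for a general Lipschitz domain $E(\Omega,\beta)/\beta^2$ need not converge \cite{DP}. On the other hand, the bound $E\ge-\beta^2-O(\beta)$ holds in the exterior of any convex body \cite{BKMP}.

These works deduce the asymptotics from a given structure of the boundary. Here we ask for which sets the asymptotics hold, and we obtain necessary and sufficient conditions without assuming any smoothness in advance. By \cite{P}, the interior eigenvalue can satisfy \eqref{eq-two} in the presence of reflex corners. To detect smoothness one therefore has to use both sides of the boundary.

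We now describe the setting. Definition \eqref{eq-def} makes sense, with values in $[-\infty,+\infty)$, for every set $\Omega$ of locally finite perimeter and positive measure. In that case $\sigma$ is the perimeter measure and $\nu$ is the measure-theoretic outward normal. We put
\[
\Sigma:=\supp\sigma,\qquad \Omega^+:=\Omega,\qquad \Omega^-:=\RR^n\setminus\Omega .
\]
A point belongs to $\Sigma$ iff each of its neighborhoods meets both $\Omega^\pm$ in positive measure. We always modify $\Omega$ on a null set so that $\partial\Omega=\Sigma$, see \cite[Proposition 12.19]{Mag}. We say that $\Omega$ is $C^1$ (or $C^{1,\theta}$) near $x\in\Sigma$ if near $x$, in suitable orthonormal coordinates and up to a null set, it is the subgraph $\{x_n<g(x')\}$ of a function $g$ of this class. The closed set of the points of $\Sigma$ near which $\Omega$ is not $C^1$ is denoted by $\sing\Omega$. The mean curvature of a Lipschitz graph is the distribution
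\[
\cM g:=-\Div\frac{\nabla g}{\sqrt{1+|\nabla g|^2}}.
\]

For $x\in\Sigma$, we call $\Omega$ \emph{$\eps$-flat in the ball $B(x,r)$} if there is a unit vector $e$, the direction of flatness, such that
\[
\{y\in B(x,r):\ \pm(y-x)\cdot e<-\eps r\}\subset\Omega^\pm .
\]
Let $\omega$ be the volume of the unit ball of $\RR^{n-1}$. We call $\Omega$ a \emph{vanishing chord-arc set} if for each $\eps>0$ there is $r_\eps>0$ such that, for all $x\in\Sigma$ and $r<r_\eps$,
\begin{equation}\label{eq-vca}
\Omega\text{ is $\eps$-flat in }B(x,r)\quad\text{and}\quad\sigma\big(B(x,r)\big)\le(1+\eps)\omega r^{n-1}.
\end{equation}
This class is familiar from the theory of harmonic measure \cite{KT1}. It contains all bounded $C^1$ domains and also some domains which are not Lipschitz. Finally, let
\[
R(\beta):=\max_\pm\big|E(\Omega^\pm,\beta)+\beta^2\big|.
\]
The main result is the following characterization.

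\begin{theorem}\label{thm1}
Let $\Omega\subset\RR^n$ be a bounded set of finite perimeter and positive measure. Assume that $n\le5$, or that $n$ is arbitrary and $\Omega$ is Lipschitz. Then, as $\beta\to+\infty$:
\begin{itemize}
\item[(a)] $R(\beta)=o(\beta^2)$ iff $\Omega$ is a vanishing chord-arc set;
\item[(b)] for each $\theta\in(0,1)$, $R(\beta)=O\big(\beta^{\frac2{1+\theta}}\big)$ iff $\Omega$ is $C^{1,\theta}$;
\item[(c)] $R(\beta)=O(\beta)$ iff $\Omega$ is $C^1$ and its mean curvature belongs to $L^\infty$.
\end{itemize}
\end{theorem}

For general sets, all three assertions fail from dimension six on.

\begin{theorem}\label{thm2}
Let $n\ge6$ and $\theta\in(0,1)$. If a bounded set $\Omega\subset\RR^n$ of finite perimeter and positive measure satisfies $R(\beta)=O\big(\beta^{\frac2{1+\theta}}\big)$, then $\sing\Omega$ has Hausdorff dimension at most $n-6$, and $\Omega$ is $C^{1,\theta}$ near all other points of $\Sigma$. Moreover, there is a bounded open set in $\RR^n$ with $R(\beta)=O(\beta)$ which is not a vanishing chord-arc set and whose singular set is non-empty and has dimension $n-6$.
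\end{theorem}

For Lipschitz domains we can also settle the validity of \eqref{eq-two} using one side only. For any set of locally finite perimeter define
\begin{equation}\label{eq-hmax}
H_\mx(\Omega):=\sup\ \Div\frac{\nabla\phi}{|\nabla\phi|}(x).
\end{equation}
The supremum is taken over all $x\in\Sigma$ and all $\phi$, smooth near $x$, such that $\nabla\phi(x)\ne0$ and $\phi|_{\overline\Omega}$ has a local maximum at $x$. Thus $H_\mx$ is the supremum of the mean curvatures of the smooth hypersurfaces touching $\Omega$ from outside. It has its usual value for smooth domains and for the domains of \cite{P}.

\begin{theorem}\label{thm3}
For every open set $\Omega\subset\RR^n$ with a non-empty compact Lipschitz boundary,
\[
\lim_{\beta\to+\infty}\frac{-E(\Omega,\beta)-\beta^2}{\beta}=H_\mx(\Omega)\in(-\infty,+\infty].
\]
If this value is finite, then $E_j(\Omega,\beta)=-\beta^2-H_\mx(\Omega)\beta+o(\beta)$ for each fixed $j$.
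\end{theorem}

Theorems \ref{thm1} and \ref{thm2} rest on a result of Bernstein type. Call a set of locally finite perimeter with $\Sigma\ne\emptyset$ \emph{extremal} if $E(\Omega^\pm,\beta)\ge-\beta^2$ for all $\beta>0$. Equivalently, both of its sides satisfy the trace inequality of the half-space,
\[
\int f^2\dd\sigma\le2\|f\|_{L^2(\Omega^\pm)}\|\nabla f\|_{L^2(\Omega^\pm)} .
\]

\begin{theorem}\label{thm4}
For $n\le5$ every extremal set in $\RR^n$ is a half-space. The Simons cone $\{(x,y)\in\RR^3\times\RR^3:|x|<|y|\}$ is extremal in $\RR^6$.
\end{theorem}

These statements resemble the regularity theory of perimeter minimizers, where singularities start in dimension eight \cite{Giu,Mag}. We will see that the boundary of an extremal set is stationary for the area, but the stability inequality is obtained only with a factor $\frac12$ in front of the curvature term. This factor moves the critical dimension to six. Theorem \ref{thm1} can also be viewed as a spectral counterpart of the two-phase problem for harmonic measure \cite{KT2,Eng}.

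Several tools come from earlier work. Exponential test functions were used for the Robin problem in \cite{GS,DK}. We also use Moser's iteration \cite{Mos}, De Giorgi's improvement of flatness in the compactness form familiar from \cite{Sav}, and Federer's dimension reduction. The flatness of $\frac12$-stable minimal cones in $\RR^n$, $3\le n\le5$, is a case of \cite[Proposition 1.6]{HLW}, which refines the argument of Simons \cite{Sim}; we include the short computation.

\section{Exponential test functions}\label{sec2}

In this section we relate the eigenvalue to the quantity \eqref{eq-hmax}. From now on, the sets $\Omega$ and $\Omega_j$ have locally finite perimeter and non-empty boundary. The basic facts on such sets (the Gauss--Green formula, compactness, the relative isoperimetric inequality, and De Giorgi's theorem on blow-ups at $\sigma$-a.e.\ point) can be found in \cite{Mag}. We write $B_r:=B(0,r)$, $\|f\|:=\|f\|_{L^2(\Omega)}$ and $\Omega_{x,r}:=(\Omega-x)/r$. Then
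\begin{equation}\label{eq-scale}
E(\Omega_{x,r},\beta)=r^2E(\Omega,\beta/r).
\end{equation}

For each $r>0$ there is a smooth partition $\sum\chi_i^2=1$ of $\RR^n$ with supports of diameter less than $r$ and with $\sum|\nabla\chi_i|^2\le C_nr^{-2}$. One has $h_\beta(f)=\sum h_\beta(\chi_if)-\sum\|f\nabla\chi_i\|^2$. Consequently, if $\lambda\ge0$ and $h_\beta(f)\ge-\lambda\|f\|^2$ for every $f$ supported in a ball of radius $r$ centered on $\Sigma$, then
\begin{equation}\label{eq-ims}
E(\Omega,\beta)\ge-\lambda-C_nr^{-2}.
\end{equation}

Let $\chi$ be Lipschitz with compact support, let $\phi$ be smooth with $|\nabla\phi|=1$ near $\supp\chi$, and put $f=\chi e^{\beta\phi}$. Then
$|\nabla f|^2+\beta^2f^2=e^{2\beta\phi}|\nabla\chi|^2+\beta\nabla(f^2)\cdot\nabla\phi$,
and the Gauss--Green formula gives
\begin{equation}\label{eq-id}
h_\beta(f)+\beta^2\|f\|^2=\int_\Omega e^{2\beta\phi}\big(|\nabla\chi|^2-\beta\chi^2\Delta\phi\big)\dd x-\frac\beta2\int f^2|\nu-\nabla\phi|^2\dd\sigma .
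\end{equation}
In particular, if $E(\Omega,\beta)\ge-\beta^2-\lambda$, then the choice $\phi=x_n$ yields
\begin{equation}\label{eq-cacc}
\frac\beta2\int\chi^2e^{2\beta x_n}|\nu-e_n|^2\dd\sigma\le\int_\Omega e^{2\beta x_n}\big(|\nabla\chi|^2+\lambda\chi^2\big)\dd x .
\end{equation}

\begin{lemma}\label{lem-up}
If $H<H_\mx(\Omega)$, then $E(\Omega,\beta)\le-\beta^2-H\beta$ for large $\beta$. If, in addition, $\Omega$ has a compact Lipschitz boundary and $H_\mx(\Omega)<\infty$, the same holds for each $E_j(\Omega,\beta)$.
\end{lemma}

\begin{proof}
Choose $H'>H$ and a pair $(x,\phi)$ in \eqref{eq-hmax} with curvature greater than $H'$. Subtracting $|\cdot-x|^4$ from $\phi$ makes the maximum strict and preserves the curvature at $x$. Next replace $\phi$ by the signed distance to its level set through $x$. On some closed ball $\overline B(x,r)$ we then have $|\nabla\phi|=1$ and $\Delta\phi>H'$. Moreover, $\phi(x)=0$, and $\phi<0$ at the other points of $\overline\Omega\cap\overline B(x,r)$.

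Let $\chi\in C_c^\infty(B(x,r))$ equal $1$ near $x$. Then $\phi\le-c<0$ on $\overline\Omega\cap\supp\nabla\chi$, and \eqref{eq-id} gives
\[
h_\beta(f)+(\beta^2+H'\beta)\|f\|^2\le Ce^{-2c\beta}.
\]
Since $\phi>-c/2$ near $x\in\Sigma$, we have $\|f\|^2\ge c'e^{-c\beta}$ with $c'>0$. The first assertion follows.

For the second one it suffices to find infinitely many points of $\Sigma$ which can be touched with curvature greater than $H$, because the test functions can then be given disjoint supports. For $p\in\RR^n$ let $x_p$ maximize $\phi(y)+p\cdot y$ on $\overline\Omega\cap\overline B(x,r)$. Then $x_p\to x$ as $p\to0$, so $x_p$ is such a point for small $p$. If there were only finitely many of them, we would have $x_p=x$ for all small $p$. This would give $\phi(y)\le-c''|y-x|$ on $\overline\Omega\cap\overline B(x,r)$ with $c''>0$. Then $\phi+N|\cdot-x|^2$ would be admissible in \eqref{eq-hmax} for every $N$, and $H_\mx(\Omega)=\infty$.
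\end{proof}

If $\Omega^-$ has an interior point $z$, the function $\phi=-|\cdot-z|$ shows that $H_\mx(\Omega)>-\infty$. Therefore
\begin{equation}\label{eq-upper}
E(\Omega,\beta)\le-\beta^2+O(\beta)\quad\text{whenever $\Omega^-$ has an interior point.}
\end{equation}

\begin{lemma}\label{lem-graph}
Let $D\subset\RR^{n-1}$ be open, $I$ an open interval, and $g:D\to I$ Lipschitz. Suppose that $\Omega$ coincides with $\{x_n<g(x')\}$ in $D\times I$, and let $H\in\RR$.
\begin{itemize}
\item[(i)] If $H_\mx(\Omega)\le H$, then $\cM g\le H$ in the sense of distributions.
\item[(ii)] If $\cM g\le H$, then $h_\beta(f)\ge-(\beta^2+H\beta)\|f\|^2$ for all $f$ supported in $D\times I$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We use the usual passage from viscosity to weak subsolutions, cf.\ \cite{JJ}. If $P$ is smooth and $g-P$ has a local maximum at a point of $D$, then $\cM P\le H$ at this point: take $\phi=x_n-P(x')$ in \eqref{eq-hmax}. Extend $g$ to a Lipschitz function on $\RR^{n-1}$ and put
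\[
g_t(y):=\max_{z\in\RR^{n-1}}\big(g(y+tz)-t|z|^2/2\big),\qquad t>0.
\]
The maximizers $z$ are uniformly bounded, and $D^2g_t\ge-1/t$. Wherever $g_t$ is differentiable, $\nabla g_t(y)$ equals the maximizer. Hence $\nabla g_t\to\nabla g$ a.e.\ along any sequence $t\to0$.

Fix $0\le\zeta\in C_c^\infty(D)$. If $g_t-P$ has a local maximum at $y$, then $g-P(\cdot-tz)$ has one at $y+tz$. By Alexandrov's theorem on second derivatives, for small $t$ the pointwise value of $\cM g_t$ is therefore at most $H$ a.e.\ on $\supp\zeta$. For smooth $u$ one has $\cM u=-\tr\big(A(\nabla u)D^2u\big)$ with a continuous matrix function $0\le A\le1$. So for the mollifications $u$ of $g_t$ the functions $\cM u$ are bounded above by $(n-1)/t$, and they converge a.e.\ to the pointwise value of $\cM g_t$. Fatou's lemma gives
\[
\int\frac{\nabla g_t\cdot\nabla\zeta}{\sqrt{1+|\nabla g_t|^2}}\le H\int\zeta ,
\]
and it remains to let $t\to0$.

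(ii) We may assume that $f$ is smooth. Put $F=f^2$ and $W=\sqrt{1+|\nabla g|^2}$. Testing $\cM g\le H$ with the Lipschitz function $\zeta(x')=\int_{-\infty}^{g(x')}F\dd x_n$ we obtain
\[
\int_DF\big(x',g(x')\big)\frac{|\nabla g|^2}{W}\dd x'\le H\int_\Omega F-\int_\Omega\frac{\nabla g\cdot\nabla_{x'}F}{W}.
\]
Add the identity $\int_DF(x',g(x'))W^{-1}\dd x'=\int_\Omega W^{-1}\partial_nF$. As $(-\nabla g,1)/W$ is a unit vector, the result is $\int F\dd\sigma\le\int_\Omega(HF+|\nabla F|)$. Now multiply by $\beta$ and use $\beta|\nabla F|\le|\nabla f|^2+\beta^2f^2$.
\end{proof}

\section{Density estimates and compactness}\label{sec3}

We first show that a lower bound on the eigenvalue forces $\Omega$ to have a definite weighted volume near each boundary point. The proof is a Moser iteration in which the Robin parameter plays the role of the exponent.

\begin{lemma}\label{lem-moser}
Let $\rho>0$ and $\beta\ge1/\rho$, and assume that $E(\Omega,p\beta)\ge-p^2(\beta^2+\rho^{-2})$ for all $p\ge1$. Then for every $y\in\Sigma$,
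\[
\beta\int_{\Omega\cap B(y,\rho)}e^{2\beta(x_n-y_n)}\dd x\ge c\rho^{n-1},
\]
where $c>0$ depends on $n$ only.
\end{lemma}

\begin{proof}
By \eqref{eq-scale} we may take $y=0$ and $\rho=1$. Let $q=n/(n-1)$ and $r_k=(1+2^{-k})/2$. For a fixed $k\ge0$ put
\[
s=q^k\beta,\qquad L=2^{k+2}\ge q^k,\qquad M=\int_{\Omega\cap B_{r_k}}e^{2sx_n}\dd x,\qquad I_k=sM .
\]
Take a Lipschitz function $0\le\chi\le1$ which equals $1$ on $B_{r_{k+1}}$, vanishes outside $B_{r_k}$ and has $|\nabla\chi|\le L$. Let $F=\chi^2e^{2sx_n}$. By \eqref{eq-cacc} with the parameter $s$ and $\lambda=q^{2k}$,
\[
\int F|\nu-e_n|^2\dd\sigma\le\frac{4L^2M}{s}.
\]
Since $s,L\ge1$, it follows that
\[
\int F\dd\sigma=\int_\Omega\partial_nF\dd x+\frac12\int F|\nu-e_n|^2\dd\sigma\le6L^2sM .
\]
Let $V_i$ be the total variation of $\partial_i(F1_\Omega)$, so that $V_i\le\int_\Omega|\partial_iF|+\int F|\nu_i|\dd\sigma$. Then $V_n\le10L^2sM$. For $i<n$ we have $|\nu_i|\le|\nu-e_n|$, and the Cauchy--Schwarz inequality gives $V_i\le7L^2M$. The Gagliardo--Nirenberg inequality now yields
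\[
\|F1_\Omega\|_{L^q}\le(V_1\cdots V_n)^{1/n}\le10L^2s^{1/n}M .
\]
As $1+q/n=q$, this implies $I_{k+1}\le q(10L^2)^qI_k^q\le C^{k+1}I_k^q$ with $C=C(n)$. By iteration, $I_k^{1/q^k}\le C'I_0$ for all $k$, with $C'=C'(n)$. On the other hand, $I_k\ge|\Omega\cap B_r|\,e^{-2q^k\beta r}$ and $|\Omega\cap B_r|>0$ for each $r\in(0,\frac12)$. Hence $\liminf I_k^{1/q^k}\ge1$, and $I_0\ge1/C'$.
\end{proof}

For $\eps\in[0,1]$ let $\cS_\eps$ be the class of the sets satisfying
\[
E(\Omega^\pm,\beta)\ge-(1+\eps)\beta^2\quad\text{for all positive }\beta\ge\eps .
\]
Thus $\cS_0$ consists of the extremal sets. If $\Omega\in\cS_\eps$, $x\in\Sigma$ and $\eps r\le1$, then
\begin{equation}\label{eq-dens}
|\Omega^\pm\cap B(x,r)|\ge cr^n,\qquad cr^{n-1}\le\sigma\big(B(x,r)\big)\le Cr^{n-1},
\end{equation}
with positive constants depending on $n$ only. Indeed, the first bound is Lemma \ref{lem-moser} with $\rho=r$ and $\beta=1/r$. The second one follows by the relative isoperimetric inequality. For the third one, test $h_{1/r}$ on a cut-off function between $B(x,r)$ and $B(x,2r)$. By Lebesgue's density theorem, \eqref{eq-dens} also implies $|\Sigma|=0$.

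We will write $\Omega_j\to\Omega$ if $1_{\Omega_j}\to1_\Omega$ in $L^1_{\mathrm{loc}}$, $\sigma_j\to\sigma$ weakly as Radon measures, and $\dist(\cdot,\Sigma_j)\to\dist(\cdot,\Sigma)$ locally uniformly. In that case every compact subset of $\Omega^\pm\setminus\Sigma$ lies in $\Omega_j^\pm$ for large $j$.

\begin{lemma}\label{lem-comp}
If $\Omega_j\in\cS_{\eps_j}$, $\eps_j\to0$ and $0\in\Sigma_j$, then a subsequence converges in the above sense to an extremal set.
\end{lemma}

\begin{proof}
By \eqref{eq-dens} we may assume that $1_{\Omega_j}\to1_\Omega$ in $L^1_{\mathrm{loc}}$ and that $\sigma_j$ converges weakly to a measure $\mu\ge\sigma$. Each point of $\supp\mu$ is a limit of points of $\Sigma_j$. Each accumulation point $x$ of points of $\Sigma_j$ inherits the first bound in \eqref{eq-dens}, so it lies in $\Sigma$. Thus $\supp\mu=\Sigma$, and the distance functions converge.

By the relative isoperimetric inequality, $\mu(B(x,r))\le Cr^{n-1}\le C'\sigma(B(x,r))$ for $x\in\Sigma$. Hence $\mu=m\sigma$ with $1\le m\le C'$. Passing to the limit for a fixed test function $f$ we get
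\[
\beta\int f^2m\dd\sigma\le\int_{\Omega^\pm}\big(|\nabla f|^2+\beta^2f^2\big)\dd x\qquad\text{for all }\beta>0 .
\]
In particular, $\Omega$ is extremal. It remains to show that $m=1$. Apply the last inequality to $f((\cdot-x)/r)$ with $\beta=1/r$ and let $r\to0$. For $\sigma$-a.e.\ $x$, De Giorgi's theorem and the Lebesgue point property give, in coordinates with $\nu(x)=e_n$,
\[
m(x)\int_{\RR^{n-1}}f(y',0)^2\dd y'\le\int_{\{y_n<0\}}\big(|\nabla f|^2+f^2\big)\dd y .
\]
Taking $f(y)=\chi(y/N)e^{y_n}$ with a cut-off function $\chi$ and letting $N\to\infty$, we obtain $m(x)\le1$.
\end{proof}

\section{Smoothness of flat boundaries}\label{sec4}

Fix $\theta\in(0,1)$ and put $a:=2/(1+\theta)\in(1,2)$. For $\kappa\in(0,1]$ let $\cT_\kappa\subset\cS_1$ be the class of the sets satisfying
\[
E(\Omega^\pm,\beta)\ge-\beta^2-(\kappa\beta)^a\quad\text{for all }\beta\ge1 .
\]
By \eqref{eq-scale}, $\Omega\in\cT_\kappa$ implies $\Omega_{x,r}\in\cT_{\kappa r^\theta}$ for $r\le1$. Our goal in this section is the following statement, which applies in particular to extremal sets.

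\begin{lemma}\label{lem-reg}
Assume that $E(\Omega^\pm,\beta)\ge-\beta^2-O(\beta^a)$ as $\beta\to+\infty$. Then $\Omega$ is $C^{1,\theta}$ near each point of $\Sigma\setminus\sing\Omega$. If $x\in\Sigma$ and $r_j\to0$, then along a subsequence $\Omega_{x,r_j}$ converges to an extremal set $K$, and every accumulation point of points $y_j\in\sing\Omega_{x,r_j}$ belongs to $\sing K$.
\end{lemma}

The main step is an improvement of flatness.

\begin{lemma}\label{lem-flat}
There are $\tau,\eta\in(0,\frac18)$, depending on $n$ and $\theta$, with the following property. If $0<\eps\le\eta$, $\Omega\in\cT_{\eta\eps}$, $0\in\Sigma$ and $\Omega$ is $\eps$-flat in $B_1$, then $\Omega$ is $\tau^\theta\eps$-flat in $B_\tau$.
\end{lemma}

\begin{proof}
Let $D=\{x'\in\RR^{n-1}:|x'|<\frac12\}$. Choose $\tau$ so small that every harmonic function $v$ on $D$ with $|v|\le1$ and $v(0)=0$ satisfies
\begin{equation}\label{eq-harm}
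|v(x')-\nabla v(0)\cdot x'|\le\tfrac12\tau^{1+\theta}\quad\text{for }|x'|\le\tau .
\end{equation}
Suppose that no $\eta$ works. Then there are counterexamples $\Omega_j\in\cT_{\eta_j\eps_j}$ with $\eps_j\le\eta_j\to0$, and we may assume that they are $\eps_j$-flat in $B_1$ in the direction $e_n$.

Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac14,\frac14]$. For a fixed $b\ge1$ put $\beta=b/\eps_j$ and
\[
w_j(x')=2\beta\int_\RR\zeta(x_n)^2\,1_{\Omega_j}(x',x_n)\,e^{2\beta x_n}\dd x_n\le e^{2b},\qquad x'\in D .
\]
Below, the integrals with respect to $\sigma_j$ are taken over $D\times(-\frac12,\frac12)$. In this cylinder $|\beta x_n|\le b$ on $\Sigma_j$, and the mass of $\sigma_j$ is bounded by \eqref{eq-dens}. For $\chi\in C_c^\infty(D)$ apply \eqref{eq-cacc} to $\chi(x')\zeta(x_n)$, with $\lambda=(\eta_jb)^a\to0$. The term containing $\zeta'$ is exponentially small, so
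\begin{equation}\label{eq-tilt}
\beta^2\int\chi^2e^{2\beta x_n}|\nu_j-e_n|^2\dd\sigma_j\le\int_Dw_j|\nabla\chi|^2\dd x'+o(1),\qquad j\to\infty .
\end{equation}
In particular, $\int|\nu_j-e_n|^2\dd\sigma_j=O(\eps_j^2)$ over compact subsets of $D$.

\emph{Step 1: a limit graph.} Consider the stretched sets
\[
G_j=\{(x',t)\in D\times(-2,2):(x',\eps_jt)\in\Omega_j\},
\]
and write $\nu_j=(\nu_j',\nu_{j,n})$. Over a compact subset of $D$, the mass of $\nabla_{x'}1_{G_j}$ is $\eps_j^{-1}\int|\nu_j'|\dd\sigma_j=O(1)$. The mass of $\partial_t1_{G_j}$ is also bounded. Its positive part comes from the points with $\nu_{j,n}<0$, so it has mass $O(\eps_j^2)$. Hence a subsequence of $1_{G_j}$ converges in $L^1$ to an indicator function which is non-increasing in $t$. The limit set has the form $\{t<v(x')\}$ with $|v|\le1$. It follows that $w_j\to w:=e^{2bv}$ in $L^1(D)$ for every $b\ge1$.

\emph{Step 2: $v$ is harmonic.} Let $Z\in C_c^\infty(D,\RR^{n-1})$. The Gauss--Green formula and the identity $1-\nu_{j,n}=\frac12|\nu_j-e_n|^2$ give
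\begin{align*}
\int_Dw_j\Div(\chi Z)\dd x'&=2\beta\int e^{2\beta x_n}\chi\,Z\cdot\nu_j'\dd\sigma_j,\\
\int_Dw_j|Z|^2\dd x'&=\int e^{2\beta x_n}|Z|^2\dd\sigma_j+o(1).
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{eq-tilt} we obtain in the limit
\[
\Big|\int_Dw\Div(\chi Z)\Big|\le2\Big(\int_Dw|\nabla\chi|^2\Big)^{1/2}\Big(\int_Dw|Z|^2\Big)^{1/2}.
\]
Therefore $w$ and $v$ belong to $H^1_{\mathrm{loc}}(D)$, and
\[
b^2\int_De^{2bv}\chi^2|\nabla v|^2\le\int_De^{2bv}|\nabla\chi|^2 .
\]
By approximation we may take $\chi=\psi e^{-bv}$ with $\psi\in C_c^\infty(D)$. This gives $b\int\nabla v\cdot\nabla(\psi^2)\le\int|\nabla\psi|^2$. Since $b$ is arbitrarily large, $\int\nabla v\cdot\nabla(\psi^2)\le0$. The same argument for $\Omega_j^-$, with $x_n$ and $v$ replaced by $-x_n$ and $-v$, gives the opposite inequality. Every test function is a difference of two squares of test functions, so $v$ is harmonic.

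\emph{Step 3: uniform convergence.} Let $y_j\in\Sigma_j\cap B_{1/4}$, and suppose that $y_j'\to y'$ and $y_{j,n}/\eps_j\to t$ along a subsequence. For fixed $b\ge1$ and $\rho\in(0,\frac18)$, Lemma \ref{lem-moser} applies to $\Omega_j$ when $j$ is large, because $(\eta_jbp)^a\le p^2\rho^{-2}$ for all $p\ge1$. In the limit it gives
\[
\int_{|x'-y'|<\rho}e^{2bv(x')}\dd x'\ge c\rho^{n-1}e^{2bt},
\]
with $c$ independent of $b$ and $\rho$. Letting first $\rho\to0$ and then $b\to\infty$, we get $t\le v(y')$. The sets $\Omega_j^-$ give the opposite inequality. Thus $v(0)=0$ and
\[
\sup\big\{|y_n-\eps_jv(y')|:y\in\Sigma_j\cap B_{1/4}\big\}=o(\eps_j).
\]

Let $e^j$ be the unit vector in the direction of $(-\eps_j\nabla v(0),1)$. By \eqref{eq-harm}, for large $j$ the two connected sets $\{y\in B_\tau:\pm y\cdot e^j<-\tau^{1+\theta}\eps_j\}$ do not meet $\Sigma_j$. They contain the points $\mp\tau e_n/2\in\Omega_j^\pm$, so they lie in $\Omega_j^\pm$. Hence $\Omega_j$ is $\tau^\theta\eps_j$-flat in $B_\tau$, a contradiction.
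\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-reg}]
We claim that a set of the class $\cT_{\eta^2}$ which has $0\in\Sigma$ and is $\eta/4$-flat in $B_1$ is $C^{1,\theta}$ near $0$. Indeed, for each $x\in\Sigma\cap B_{1/2}$ it is $\eta$-flat in $B(x,\frac12)$. By Lemma \ref{lem-flat} and induction, it is $\eta\tau^{k\theta}$-flat in $B(x,\tau^k/2)$ for all $k$. Consecutive directions of flatness differ by $O(\tau^{k\theta})$. So they converge to a unit vector $e(x)$, and the set is $Cr^\theta$-flat in $B(x,r)$ in the direction $e(x)$ for all $r\le\frac12$. Comparing the balls $B(y,|x-y|)\subset B(x,2|x-y|)$ we find
\[
|e(x)-e(y)|\le C|x-y|^\theta,\qquad|(y-x)\cdot e(x)|\le C|x-y|^{1+\theta}
\]
for $x,y\in\Sigma\cap B_{1/8}$. In a small cylinder around $0$, each line parallel to $e(0)$ passes from $\Omega^+$ to $\Omega^-$, and by these inequalities it meets $\Sigma$ only once. The same inequalities show that the resulting graph is $C^{1,\theta}$ with normal $e(x)$. This proves the claim.

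Under the hypothesis of the lemma, \eqref{eq-scale} shows that for each $\eps\in(0,1]$ one has $\Omega_{x,r}\in\cS_\eps\cap\cT_\eps$ for all small $r$, uniformly in $x$. So the claim applies, after rescaling, at every point near which $\Omega$ is $C^1$. The limit $K$ exists by Lemma \ref{lem-comp}. Finally, let $y_j\in\partial\Omega_{x,r_j}$ converge to a point $y\in\partial K\setminus\sing K$. For a small fixed $\rho$ and large $j$, the set $\Omega_{x,r_j}$ is then $\eta/4$-flat in $B(y_j,\rho)$. By the claim, $y_j\notin\sing\Omega_{x,r_j}$.
\end{proof}

\section{Extremal sets and minimal surfaces}\label{sec5}

Throughout this section $\Omega$ is extremal, $U:=\Omega\setminus\Sigma$ is its interior, and $d:=\dist(\cdot,\Sigma)$. We will show that $\Sigma$ is a generalized minimal hypersurface.

\begin{lemma}\label{lem-min}
The following assertions hold.
\begin{itemize}
\item[(i)] The distribution $\mu:=-\Delta d$ is a non-negative measure on $U$, and for each $N>0$ one has $\mu(U\cap B_N\cap\{d<t\})=O(t^2)$ as $t\to0$.
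\item[(ii)] $\Sigma$ is stationary: $\int(\Div X-\nu\cdot DX\,\nu)\dd\sigma=0$ for all $X\in C_c^\infty(\RR^n,\RR^n)$.
\item[(iii)] $\Sigma\setminus\sing\Omega$ is a smooth minimal hypersurface, and its second fundamental form $A$ satisfies
\begin{equation}\label{eq-stab}
\frac12\int|A|^2\chi^2\dd\sigma\le\int|\nabla_\Sigma\chi|^2\dd\sigma,\qquad\chi\in C_c^\infty(\Sigma\setminus\sing\Omega).
\end{equation}
\end{itemize}
\end{lemma}

The proof needs a version of the formula for the one-sided Minkowski content, cf.\ \cite{ACV}. Fix $0\le\varrho\in C_c^\infty(0,1)$ with $\int\varrho=1$ and put $\varrho_t(s)=t^{-1}\varrho(s/t)$.

\begin{lemma}\label{lem-tube}
One has $|B_N\cap\{d<t\}|\le C_Nt$ for all $t>0$. For every continuous function $G$ with compact support in $\RR^n\times S^{n-1}$,
\[
\lim_{t\to0}\int_U\varrho_t(d)\,G(x,-\nabla d)\dd x=\int G\big(y,\nu(y)\big)\dd\sigma(y).
\]
\end{lemma}

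\begin{proof}
If $d(x)<t$, then $\sigma(B(x,2t))\ge ct^{n-1}$ by \eqref{eq-dens}. Integrating over these $x\in B_N$ gives the first assertion for $t\le1$, and for $t>1$ it is trivial. By Fubini's theorem, the integral over $U$ equals $\int J_t\dd\sigma$, where
\[
J_t(y)=\int_{U\cap B(y,2t)}\frac{\varrho_t(d(x))\,G(x,-\nabla d(x))}{\sigma(B(x,2t))}\dd x .
\]
For $t\le1$ the functions $J_t$ are uniformly bounded and vanish outside a fixed ball.

For $\sigma$-a.e.\ $y$ we have $\Omega_{y,t}\to\{z:z\cdot\nu(y)<0\}$ as $t\to0$, by De Giorgi's theorem and Lemma \ref{lem-comp}. Write $x=y+tz$ and $s=-z\cdot\nu(y)$. For $0<s<2$ we then have $d(x)/t\to s$. The rescaled nearest points converge as well, so $\nabla d(x)\to-\nu(y)$ wherever the gradients exist. Moreover, $t^{1-n}\sigma(B(x,2t))\to\omega(4-s^2)^{(n-1)/2}$, which is exactly the area of the section of $B_2$ at depth $s$. Therefore $J_t(y)\to G(y,\nu(y))\int\varrho$, and dominated convergence completes the proof.
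\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-min}]
(i) For smooth boundaries, the superharmonicity of $d$ is a known consequence of mean convexity \cite{LLL}. In our case, Lemma \ref{lem-up} gives $H_\mx(\Omega^-)\le0$. Let a smooth function $\psi$ touch $d$ from below at $x\in U$, and let $y\in\Sigma$ be a nearest point to $x$. Then $\psi$ touches $|\cdot-y|$ from below. So $e:=\nabla\psi(x)$ equals $(x-y)/|x-y|$, and $\partial_e^2\psi(x)\le0$. For $z\notin U$ close to $y$,
\[
\psi(z+x-y)\le d(z+x-y)\le|x-y|=\psi(x).
\]
Thus $\psi(\cdot+x-y)$ is admissible at $y$ in the definition of $H_\mx(\Omega^-)$. This gives $\Delta\psi(x)\le\partial_e^2\psi(x)\le0$. Hence $d$ is superharmonic in $U$, that is, $\mu\ge0$.

Let $F\ge0$ be Lipschitz with compact support in $\RR^n$. Test $\mu=-\Delta d$ with $F\int_0^d\varrho_t(s)\dd s$ and let $t\to0$. By monotone convergence and Lemma \ref{lem-tube},
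\[
\int_UF\dd\mu=\int_U\nabla F\cdot\nabla d\dd x+\int F\dd\sigma .
\]
Take $F=f^2$, multiply by $\beta$ and use $E(\Omega,\beta)\ge-\beta^2$. We obtain $\beta\int_Uf^2\dd\mu\le\int_U|\nabla f+\beta f\nabla d|^2\dd x$. For $f=\chi e^{-\beta d}$ with $\chi\in C_c^\infty(\RR^n)$ this reads
\begin{equation}\label{eq-key}
\beta\int_U\chi^2e^{-2\beta d}\dd\mu\le\int_Ue^{-2\beta d}|\nabla\chi|^2\dd x .
\end{equation}
The right-hand side is $O(1/\beta)$ by Lemma \ref{lem-tube}. The choice $\beta=1/t$ proves (i).

(ii) The field $Y=\varrho_t(d)X$ on $U$ is Lipschitz and has compact support in $U$. For smooth $u$, an integration by parts gives
\[
\int_U\Big(\nabla u\cdot DY\,\nabla u-\frac12|\nabla u|^2\Div Y\Big)\dd x=-\int_U(Y\cdot\nabla u)\,\Delta u\dd x .
\]
Apply this to the mollifications $u$ of $d$. They satisfy $|\nabla u|\le1$, and near $\supp Y$ the function $-\Delta u$ is the mollification of $\mu$. Since $|\nabla d|=1$ a.e.\ in $U$ and $\int_U\Div Y=0$, we obtain in the limit
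\[
\Big|\int_U\big(\Div Y-\nabla d\cdot DY\,\nabla d\big)\dd x\Big|\le\int_U|Y|\dd\mu=O(t),
\]
where (i) was used in the last step. The terms containing $\varrho_t'$ cancel on the left, and the integrand equals $\varrho_t(d)(\Div X-\nabla d\cdot DX\,\nabla d)$. Now (ii) follows from Lemma \ref{lem-tube}.

(iii) By (ii) and Lemma \ref{lem-reg}, near a regular point $\Sigma$ is the graph of a $C^{1,\theta}$ weak solution of the minimal surface equation, so it is smooth. Extend $\chi$ to a thin tubular neighborhood of its support so that it is constant along the normals near $\Sigma$. Let $\kappa_i$ be the principal curvatures. In normal coordinates the volume element has density $1+O(d)$, and since $\sum\kappa_i=0$,
\[
-\Delta d=\sum_i\frac{\kappa_i}{1-\kappa_id}=|A|^2d+O(d^2).
\]
Multiply \eqref{eq-key} by $2\beta$ and let $\beta\to\infty$. As $2\beta^2\int_0^\infty se^{-2\beta s}\dd s=\frac12$ and $2\beta\int_0^\infty e^{-2\beta s}\dd s=1$, we arrive at \eqref{eq-stab}.
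\end{proof}

\section{Proof of Theorem \ref{thm4}}\label{sec6}

Let $\Omega$ be extremal and $x\in\Sigma$. By Lemma \ref{lem-min}(ii), the monotonicity formula \cite[\S17]{Simon} applies: the function $\Theta(r)=r^{1-n}\sigma(B(x,r))$ satisfies
\begin{equation}\label{eq-mono}
\Theta(r_2)-\Theta(r_1)=\int_{B(x,r_2)\setminus B(x,r_1)}\frac{\big((y-x)\cdot\nu\big)^2}{|y-x|^{n+1}}\dd\sigma(y),\qquad r_1<r_2 .
\end{equation}
If $\Theta$ is constant, the radial derivative of $1_\Omega$ vanishes, and $\Omega$ is a cone with vertex $x$. In general, $\Theta$ is monotone, and it is bounded by \eqref{eq-dens}. Together with Lemma \ref{lem-comp}, this gives the first of the following two facts.
\begin{itemize}
\item[(A)] Every limit of $\Omega_{x,r_j}$ with $r_j\to0$ or $r_j\to\infty$ is an extremal cone.
\item[(B)] Let $n\ge3$, let $K$ be an extremal cone, and let $0\ne x\in\partial K$. Then every limit of $K_{x,r_j}$ with $r_j\to0$ is congruent to $K'\times\RR$, where $K'$ is an extremal cone in $\RR^{n-1}$.
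\end{itemize}
To see (B), note that $K_{x,r}$ is invariant under the dilations with center $-x/r$, so the limit is invariant under the translations along $x$. The test functions $f(y')\chi(y_n/N)$, $N\to\infty$, show that $K'$ is extremal.

We now prove by induction that an extremal cone $K\subset\RR^n$, $2\le n\le5$, is a half-space. For $n=2$, the boundary consists of finitely many rays, which divide the plane into at least two sectors. Suppose that one of them has opening $2\alpha<\pi$. In this sector, $-\Delta d$ is $2\cos\alpha$ times the length measure on the bisector, so the set $\{d<t\}$ has mass $2t\cot\alpha$. This contradicts Lemma \ref{lem-min}(i) for $K$ or for $K^-$. Hence $K$ is a half-plane.

Let $3\le n\le5$. By (B), the induction hypothesis and Lemma \ref{lem-reg}, we have $\sing K\subset\{0\}$. Therefore $M=\partial K\cap S^{n-1}$ is a closed embedded minimal hypersurface of the sphere, of dimension $m=n-2\le3$. Let $A_M$ be its second fundamental form and $S=|A_M|^2$. Simons' identity and the refined Kato inequality \cite{Sim,SSY} state that
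\[
\tfrac12\Delta S=|\nabla A_M|^2+(m-S)S,\qquad|\nabla S|^2\le\frac{4m}{m+2}\,S\,|\nabla A_M|^2 .
\]
For $u=(S+\delta)^{1/4}$ with $\delta>0$ they imply
\[
u^3\Delta u\ge\Big(\frac12-\frac{3m}{4(m+2)}\Big)|\nabla A_M|^2+\frac{(m-S)S}2\ge\frac{(m-S)S}{2}.
\]
Insert $\chi(x)=\psi(|x|)u(x/|x|)$ into \eqref{eq-stab} and optimize over $\psi\in C_c^\infty(0,\infty)$. The sharp Hardy constant in dimension $m+1$ is $(m-1)^2/4$, so
\begin{align*}
0&\le\int_M\Big(|\nabla u|^2-\frac S2u^2+\frac{(m-1)^2}4u^2\Big)\\
&\le\int_M\Big(\frac{(S-m)S}{2u^2}-\frac S2u^2+\frac{(m-1)^2}4u^2\Big).
\end{align*}
As $\delta\to0$, the last integral tends to $\frac14\big((m-1)^2-2m\big)\int_M\sqrt S$. The coefficient is negative for $m=1,2,3$, hence $S=0$. So the components of $M$ are great spheres. Any two great spheres intersect, so there is only one, and $K$ is a half-space.

Now let $\Omega$ be any extremal set in $\RR^n$, $n\le5$. By De Giorgi's theorem we can choose $x\in\Sigma$ with $\Theta(0+)=\omega$. By (A) and the result for cones, $\Theta(+\infty)=\omega$ as well. Thus $\Theta$ is constant, so $\Omega$ is a cone and hence a half-space.

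It remains to consider $K=\{(x,y)\in\RR^3\times\RR^3:|x|<|y|\}$. This cone is dilation invariant and congruent to its complement, so it suffices to show that $E(K,1)\ge-1$. Put
\[
r=|x|,\qquad s=|y|,\qquad p=\frac{s-r}{\sqrt2},\qquad q=\frac{s+r}{\sqrt2},
\]
and define
\[
v=(q-1)e^{-p}-(p-1)e^{-q}=e^{-p-q}\int_p^qte^t\dd t,\qquad u=\frac v{rs}.
\]
The function $v$ is real analytic in $(r,s)$ and odd in $r$. Hence $u$ is smooth on $\overline K\setminus\{0\}$, and the integral representation shows that it is positive there. We have
\[
\Delta u=\frac{v_{rr}+v_{ss}}{rs}=\frac{v_{pp}+v_{qq}}{rs}=u .
\]
On $\partial K=\{p=0\}$ one has $\partial_\nu=-\partial_p$ and $-\partial_pv=q-1+e^{-q}=v$. The normal derivative of $rs=(q^2-p^2)/2$ vanishes there, so $\partial_\nu u=u$. If $f$ vanishes near the origin, an integration by parts now gives
\[
h_1(f)+\|f\|^2=\int_Ku^2\,|\nabla(f/u)|^2\ge0 .
\]
A general $f$ can be cut off in $B_\rho$ at the cost $O(\rho^4)$. Therefore $E(K,1)\ge-1$, and Theorem \ref{thm4} is proved.

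\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec7}

\begin{proof}[Proof of Theorem \ref{thm3}]
We saw before \eqref{eq-upper} that $H_\mx(\Omega)>-\infty$. The upper bounds on the eigenvalues are given by Lemma \ref{lem-up}, which also settles the case $H_\mx(\Omega)=\infty$. If $H_\mx(\Omega)$ is finite, then Lemma \ref{lem-graph} and \eqref{eq-ims}, with a small fixed $r$, give $E(\Omega,\beta)\ge-\beta^2-H_\mx(\Omega)\beta-O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}: necessity]
Assume that $R(\beta)=o(\beta^2)$, and let $x_j\in\Sigma$, $r_j\to0$. By \eqref{eq-scale} and Lemma \ref{lem-comp}, a subsequence of $\Omega_{x_j,r_j}$ converges to an extremal set $K$ with $0\in\partial K$. We claim that $K$ is a half-space.

For $n\le5$ this is Theorem \ref{thm4}. If $\Omega$ is Lipschitz, then $K$ is the subgraph of a Lipschitz function $g$ on $\RR^{n-1}$. Lemmas \ref{lem-up} and \ref{lem-graph}(i), applied to $K^\pm$, give $\cM g=0$. Each difference $g(\cdot+z)-g$ is then a bounded entire solution of a uniformly elliptic linear equation in divergence form. It is constant by Moser's Harnack inequality \cite{Mos}, so $g$ is affine.

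By the claim and the definition of convergence, for each $\eps>0$ the conditions \eqref{eq-vca} hold in $B(x_j,r_j)$ for large $j$ in the subsequence. As $x_j$ and $r_j$ were arbitrary, $\Omega$ is a vanishing chord-arc set.

Under the spectral assumption of (b), the claim and Lemma \ref{lem-reg} show that $\sing\Omega=\emptyset$ and that $\Omega$ is $C^{1,\theta}$. Under that of (c), we have in addition $H_\mx(\Omega^\pm)<\infty$ by Lemma \ref{lem-up}. Then Lemma \ref{lem-graph}(i) gives $-H_\mx(\Omega^-)\le\cM g\le H_\mx(\Omega^+)$ for the local graph functions $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}: sufficiency]
The upper bounds follow from \eqref{eq-upper}. The arguments below apply equally to $\Omega^+$ and $\Omega^-$, so we only bound $E(\Omega,\beta)$ from below. For (c), the bound follows from Lemma \ref{lem-graph}(ii) and \eqref{eq-ims}.

For (b), let $x\in\Sigma$ and $e=\nu(x)$. On $\Sigma\cap B(x,r)$ one has $\nu\cdot e=1-\frac12|\nu-e|^2\ge1-Cr^{2\theta}$. So for $f$ supported in this ball,
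\[
(1-Cr^{2\theta})\int f^2\dd\sigma\le\int_\Omega\partial_e(f^2)\dd x\le2\|f\|\,\|\nabla f\| .
\]
By \eqref{eq-ims}, $E(\Omega,\beta)\ge-\beta^2-C'(\beta^2r^{2\theta}+r^{-2})$ for small $r$. We take $r=\beta^{-1/(1+\theta)}$.

For (a), suppose that $E(\Omega,\beta_j)<-(1+2\delta)\beta_j^2$ for some $\delta>0$ and $\beta_j\to\infty$. Use \eqref{eq-ims} with $r=L/\beta_j$, where $C_nL^{-2}\le\delta$, and rescale. We obtain sets $\Omega_j=\Omega_{x_j,1/\beta_j}$ with $x_j\in\Sigma$, and Lipschitz functions $f_j$ supported in $B_L$, such that
\begin{equation}\label{eq-contr}
\|f_j\|_{L^2(\Omega_j)}=1,\qquad\int f_j^2\dd\sigma_j\ge N_j^2+1+\delta,\qquad N_j:=\|\nabla f_j\|_{L^2(\Omega_j)} .
\end{equation}
After rotations, $\Omega_j$ is $o(1)$-flat in $B_{L+2}$ in the direction $e_n$. By \eqref{eq-vca}, a subsequence of $\sigma_j$ converges weakly in $B_{L+2}$ to a measure dominated by the Lebesgue measure of the plane $\{x_n=0\}$.

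Let $V(x,r,e)=\{y\in B(x,r):(y-x)\cdot e<-r/4\}$. For $t\in(0,1)$ denote by $f^t(x)$ the mean value of a function $f$ over $V(x,t,e_n)$. Fix $t$, let $j$ be large, and let $x\in\Sigma_j\cap B_{L+1}$. Put $r_k=2^{-k}t$. The set $\Omega_j$ is $o(1)$-flat in all the balls $B(x,r_k)$, uniformly in $x$ and $k$, in some directions $\xi_k$ with $\xi_0=e_n$. So the convex sets $V_k=V(x,r_k,\xi_k)$ lie in $\Omega_j$ and satisfy $|V_k\cap V_{k+1}|\ge cr_k^n$. The Poincar\'e inequality on these sets gives
\[
|f_j(x)-f_j^t(x)|\le C\sum_{k\ge0}\Big(r_k^{2-n}\int_{\Omega_j\cap B(x,r_k)}|\nabla f_j|^2\Big)^{1/2}.
\]
The left-hand side vanishes for $x\notin B_{L+1}$, and every ball of radius $r_k$ has $\sigma_j$-measure at most $Cr_k^{n-1}$. By Fubini's theorem,
\begin{equation}\label{eq-trace}
\|f_j-f_j^t\|_{L^2(\sigma_j)}\le C\sum_k\sqrt{r_k}\,N_j\le C'\sqrt t\,N_j,
\end{equation}
with $C'$ independent of $t$ and $j$.

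We have $|f_j^t|\le Ct^{-n/2}$ on $\Sigma_j$. So \eqref{eq-contr} and \eqref{eq-trace}, with one small value of $t$, show that $N_j$ is bounded. Passing to a subsequence, we may assume that $N_j\to N$ and that $f_j\to f$ weakly in $H^1(\{x_n<-s\})$ for every $s>0$. The squared norm of $f$ in $H^1(\{x_n<0\})$ is at most $N^2+1$. For each $t$ we have $f_j^t\to f^t$ uniformly on $\{|x_n|\le t/8\}$. Jensen's inequality and the trace inequality of the half-space give
\[
\limsup_j\int(f_j^t)^2\dd\sigma_j\le\int f^t(x',0)^2\dd x'\le\sup_{s>0}\int f(x',-s)^2\dd x'\le N^2+1 .
\]
Together with \eqref{eq-contr} and \eqref{eq-trace} this yields $\sqrt{N^2+1+\delta}\le\sqrt{N^2+1}+C'\sqrt t\,N$, which is false for small $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The smoothness outside $\sing\Omega$ is part of Lemma \ref{lem-reg}. For the dimension bound we follow Federer's argument, see \cite[Chapter 11]{Giu}. Let $\cH^s$ and $\cH^s_\infty$ denote the Hausdorff measure and the Hausdorff content. Suppose that $\cH^s(\sing\Omega)>0$ for some $s>n-6$. For $\cH^s$-a.e.\ $x\in\sing\Omega$ there are $r_j\to0$ with
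\[
\inf_j\cH^s_\infty\big(\overline B_1\cap\sing\Omega_{x,r_j}\big)>0 .
\]
Let $K$ be the limit given by Lemma \ref{lem-reg}. By that lemma, every open cover of $\overline B_1\cap\sing K$ also covers $\overline B_1\cap\sing\Omega_{x,r_j}$ for large $j$. Hence $\cH^s(\sing K)>0$.

Repeating this step and using (A), we may assume that $K$ is a cone. Repeating it at a point other than the vertex and using (B), we obtain an extremal cone $K'\subset\RR^{n-1}$ with $\cH^s(\sing K'\times\RR)>0$. Thus $\sing K'\ne\emptyset$, and $\cH^{s-1}(\sing K')>0$ if $s>1$. After $n-5$ such reductions we reach a singular extremal cone in $\RR^5$. This contradicts Theorem \ref{thm4}.

We turn to the examples. Let $\zeta$ be a smooth convex function on $[0,\infty)$ which vanishes on $[0,1]$ and grows superlinearly, and put
\[
G=\big\{(x,y)\in\RR^3\times\RR^3:\ |y|^2-|x|^2>\zeta(|x|^2+|y|^2)\big\}.
\]
This bounded open set coincides with the Simons cone in $B_1$. Its boundary is smooth away from $0$, because $\zeta(t)=t>0$ implies $\zeta'(t)>1$. Use Theorem \ref{thm4} near $0$ and Lemma \ref{lem-graph}(ii) near the other boundary points. Then \eqref{eq-ims} and \eqref{eq-upper} give $E(G^\pm,\beta)=-\beta^2+O(\beta)$. This is the required example for $n=6$.

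For $n=6+k$ with $k\ge1$, translate $G$ into $\{x_6>2\}$ and rotate it:
\[
\Omega=\big\{(x,z)\in\RR^5\times\RR^{k+1}:\ (x,|z|)\in G\big\}.
\]
The singular set is a $k$-dimensional sphere. At its points the blow-up is the product of the Simons cone and $\RR^k$, so \eqref{eq-vca} fails. Let $f$ be supported in $\{|z|>1\}$. For a fixed $\xi\in S^k$ put $g(x,\rho)=\rho^{k/2}f(x,\rho\xi)$, $\rho>0$. Then
\[
\rho^k|\nabla f|^2\ge\Big|\nabla g-\frac k{2\rho}\,g\,e_6\Big|^2\ge\Big(1-\frac1\beta\Big)|\nabla g|^2-\frac{k^2\beta}4g^2 .
\]
Integrating in polar coordinates we obtain, on each side $\Omega^\pm$ and for $\beta>1$,
\[
\frac{h_\beta(f)}{\|f\|^2}\ge\Big(1-\frac1\beta\Big)E\Big(G^\pm,\frac{\beta^2}{\beta-1}\Big)-\frac{k^2\beta}4=-\beta^2+O(\beta).
\]
By \eqref{eq-ims} and \eqref{eq-upper}, $R(\beta)=O(\beta)$.
\end{proof}

\begin{remark}
For convex domains the interior eigenvalue alone is sufficient. If $\Omega$ is bounded and convex, its graph functions are concave, so $\cM(-g)\le0$. Lemma \ref{lem-graph}(ii), \eqref{eq-ims} and \eqref{eq-upper} then give $E(\Omega^-,\beta)=-\beta^2+O(\beta)$. A convex domain is a vanishing chord-arc set iff it is $C^1$, and it has bounded mean curvature iff it is $C^{1,1}$. Therefore, in every dimension, $E(\Omega,\beta)=-\beta^2+o(\beta^2)$ iff $\Omega$ is $C^1$, and for $0<\theta\le1$,
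\[
E(\Omega,\beta)=-\beta^2+O\big(\beta^{\frac2{1+\theta}}\big)\quad\text{iff}\quad\Omega\text{ is }C^{1,\theta}.
\]
\end{remark}

\end{document}
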